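\documentclass[11pt, twoside, fleqno]{article}

\usepackage{amsmath,amsfonts,amssymb,mathrsfs,a4,enumerate,theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theorembodyfont{\upshape}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill $\Box$ \medskip}
\newcommand{\proof}{\noindent{\it Proof : }}
\newcommand{\step}[1]{\medskip\noindent{$\rhd$ #1}\par}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sH}{{\mathscr H}}
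\newcommand{\sF}{{\mathscr F}}
\newcommand{\HH}{{\mathrm H}}
\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\Cl}{{\mathrm{Cl}}}
\newcommand{\Conf}{{\mathrm{Conf}}}
\newcommand{\Sur}{{\mathrm{Sur}}}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{On the Cohen--Lenstra--Martinet heuristics\\ for Artin--Schreier extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, $\ell\neq p$ a prime and $q\not\equiv 1 \bmod \ell$ a power of $p$. Consider the cyclic extensions of degree $p$ of $\FF_q(x)$ which are ramified at infinity. We prove that the $\ell$-parts of their class groups follow the law of Cohen, Lenstra and Martinet when first the genus, and then $q$, tends to infinity. The proof compares the cohomology of wild Hurwitz spaces with that of their liftings to characteristic $0$.
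\end{abstract}

\section{Introduction}

This paper deals with the statistics of class groups in wildly ramified families of function fields. For a finite group $\Gamma$, the heuristics of Cohen, Lenstra and Martinet (\cite{CL}, \cite{CM}) predict the distribution of the prime-to-$|\Gamma|$ part of the class group of a $\Gamma$-extension. Over $\FF_q(x)$, much is known as long as $q$ is prime to $|\Gamma|$. The limit where $q$ grows before the genus is treated by Achter \cite{Achter} and by Liu, Wood and Zureick-Brown \cite{LWZ}. The harder order of limits, where the genus grows first, was reached by Ellenberg, Venkatesh and Westerland \cite{EVW} for quadratic extensions and by Kim \cite{Kim} for superelliptic curves. Landesman and Levy (\cite{LL1}, \cite{LL2}) compute each moment, for any $\Gamma$, over a fixed large field.

The results where the genus grows first rest on the homology of complex Hurwitz spaces, which is carried to characteristic $p$ by a compactification with relative normal crossings boundary. This step breaks down when $p$ divides $|\Gamma|$, as an example shows. Take the extensions $y^p-y=h(x)$ where $h$ has a pole at infinity and $r$ other poles, all simple. They lift to Kummer covers $w^p=D_1D_2^{p-1}$, where $D_1,D_2$ are monic of degrees $r+1,r$ with squarefree product. When $r\to\infty$, the number of these extensions and the number of such pairs $(D_1,D_2)$ over $\FF_q$ are respectively asymptotic to
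$$p\,q^{2r+1}\prod(1-z^2)(1-2z^2+z^3)\quad\textrm{and}\quad q^{2r+1}\prod(1-3z^2+2z^3),$$
where $z$ runs over the inverses of the norms of the primes of $\FF_q[x]$. The two Euler products differ. So even with constant coefficients, a wild Hurwitz space need not have the stable cohomology of its lifting.

We prove that this failure is exceptional, and deduce the analogue of the theorem of \cite{EVW} for $\Gamma=\ZZ/p\ZZ$ in odd characteristic $p$. Let $\sF_{q,f}$ be the set of $\Gamma$-extensions $K$ of $\FF_q(x)$ which are ramified at infinity and whose conductor has degree $f$. The class group $\Cl(K)$ of the integral closure of $\FF_q[x]$ is a module over $\ZZ[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. For a prime $\ell\ne p$ and a finite $\ZZ[\zeta]$-module $A$ of $\ell$-power order, the predicted probability is
$$\mu(A)=\frac1{|\mathrm{Aut}_\Gamma A|}\prod_{\mathfrak l\mid\ell}\ \prod_{i\ge1}\bigl(1-|\ZZ[\zeta]/\mathfrak l|^{-i}\bigr).$$
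Our main result (theorem \ref{Distribution}) is that
\begin{equation}\label{Main}
\lim_{\substack{q\to\infty\\ q\not\equiv1\bmod \ell}}\ \limsup_{f\to\infty}\ \left|\frac{|\{K\in\sF_{q,f}:\Cl(K)\otimes\ZZ_\ell\cong A\}|}{|\sF_{q,f}|}-\mu(A)\right|=0 .
\end{equation}
It comes from a statement over a fixed field (theorem \ref{Moments}). We split $\sF_{q,f}$ into \emph{types} according to the residues modulo $p$ of the ramification jumps. All but a proportion $O(\epsilon)$ of the types are what we call $\epsilon$-balanced. Let $A$ have order prime to $p$, and let $q$ be large in terms of $p$, $A$ and $\epsilon$. Then on each $\epsilon$-balanced type the average number of equivariant surjections $\Cl(K)\to A$ tends to $|(\wedge^2A)^\Gamma[q-1]|$, with a power saving error. We do not compute the moments for the remaining types, such as the one in the example above.

The geometric result behind this (theorem \ref{Comparison}) holds for every local system on the moduli space of curves. We do not construct a good compactification. We embed the Hurwitz space in an affine space of plane curves and estimate the contribution of the nearby cycles on the degenerate curves. These need not vanish, but hyperbolic localisation (\cite{Braden}, \cite{Richarz}) shows that they cancel when the conductor varies at one degenerate point. What remains is supported on the inseparable covers, which have large codimension for a balanced type. Bounding such an error by perversity and by the dimension of its support is a method we take from Katz \cite{Katz} and Sawin \cite{Sawin}. In characteristic $0$ we use the theorem of Landesman and Levy as it stands.

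\smallskip

The paper is arranged as follows. The second section defines the types and lifts the space of extensions of a given type to characteristic $0$. The third section describes the degenerate plane curves and bounds the dimension of their families.

\smallskip

The fourth section proves the comparison theorem, first locally and then globally. The fifth section draws the consequences for class groups. An appendix collects the general results on sheaves and curves that we need.

\medskip

\noindent{\bf Notation and convention:} The prime $p$ is odd, $\Gamma=\ZZ/p\ZZ$, and a $\Gamma$-extension comes with an identification of its Galois group with $\Gamma$. We put $R=\ZZ_p[\zeta]$, $\lambda=\zeta-1$ and $k=\bar\FF_p$. The indices $\eta$, $\bar\eta$ and $k$ denote the generic, geometric generic and geometric special fibres of an $R$-scheme, and $\Psi$ is the functor of nearby cycles.

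Unless otherwise stated, sheaves have coefficients in $\QQ_\ell$ for some $\ell\ne p$. All functors are derived. For a locally closed subset $Y$, we write $1_Y$ for the constant sheaf on $Y$ extended by zero. The stack of smooth proper curves of genus $g$ over $R$ is denoted by $M_g$.

The $\delta$-invariant of a point of a reduced curve is the colength of its local ring in the normalisation. A node of local equation $t_1t_2=t$ is said to have thickness $t$.

\section{Lifting of the Hurwitz spaces}

At a geometric branch point $\xi$, a $\Gamma$-extension $K$ of $\FF_q(x)$ has a ramification jump $m_\xi$, which is prime to $p$. It is the order of the pole of $h$ in a reduced equation $y^p-y=h$. The conductor has degree $f=\sum(m_\xi+1)$ and the genus is $g=(p-1)(f-2)/2$. For given $f$ the moduli space has many components (cf. \cite{PZ}), so we first cut it into pieces.

\begin{definition}[Type]
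The \emph{type} of $K\in\sF_{q,f}$ is $\tau=(f;n_2,\dots,n_{p-1})$, where $n_j$ is the number of geometric branch points $\xi\ne\infty$ with $m_\xi\equiv-j\bmod p$. To such a tuple of integers we attach
$$N=\sum_{j\ge2}n_j,\quad n_1=f-1-N,\quad m=\sum_{j\ge1}jn_j,\quad d=\lceil m/p\rceil,\quad s=d-N .$$
The tuple is \emph{admissible} if $p\nmid m$ and $s\ge1$. It is \emph{$\epsilon$-balanced} if moreover $s,n_2,\dots,n_{p-1}$ are all at least $\epsilon f$. We denote by $\sF_{q,\tau}$ the set of extensions of type $\tau$.
\end{definition}

For an extension we have $m=m_\infty+p\sum_{\xi\ne\infty}\lceil m_\xi/p\rceil$, so its type is admissible. For any admissible type we have $m\le pf$, $n_1\ge s$ and
\begin{equation}\label{Formulas}
s=\Bigl\lceil\frac1p\Bigl(f-1-\sum_{j\ge2}(p+1-j)n_j\Bigr)\Bigr\rceil .
\end{equation}
Until the end of section \ref{SectionComparison} we fix an admissible type with $g\ge2$.

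We use the deformation of Artin--Schreier to Kummer of \cite{SOS}, in homogeneous form. The polynomial
$$\Phi(y,a)=\lambda^{-p}\bigl((a+\lambda y)^p-a^p\bigr)$$
has coefficients in $R$ and reduces to $y^p-a^{p-1}y$. For two polynomials $a,b$ in $x$, the \emph{plane model} attached to $(a,b)$ is the curve $\Phi(y,a)=b$, on which $\Gamma$ acts by $y\mapsto\zeta y+a$. In characteristic $0$ it is the curve
$$w^p=F,\qquad\textrm{with } w=a+\lambda y\textrm{ and }F=a^p+\lambda^pb .$$
Translating $y$ by a polynomial $u$ preserves the curve and $F$, and has the effect
\begin{equation}\label{Gauge}
(a,b)\longmapsto\bigl(a+\lambda u,\ b-\Phi(u,a)\bigr).
\end{equation}
Given polynomials $D_2,\dots,D_{p-1}$, we always write $D=\prod_{j\ge2}D_j$ and $E=\prod_{j\ge2}D_j^j$.

\begin{definition}
Let $U'$ be the $R$-scheme of tuples $(D_2,\dots,D_{p-1},a^\flat,b^\flat)$, where $D_j$ is monic of degree $n_j$, $D$ is squarefree, $\deg a^\flat<s$ and $b^\flat$ is monic of degree $n_1$. We put $a=Da^\flat$ and $b=Eb^\flat$. Let $U\subset U'$ be the locus where $b^\flat$ is prime to $D$ and the plane model is smooth away from the zeros of $D$.
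\end{definition}

We denote by $\Conf$ the space of tuples $(D_1,\dots,D_{p-1})$ of monic polynomials of degrees $n_1,\dots,n_{p-1}$ whose product is squarefree.

\begin{proposition}\label{Lifting}
The following properties hold.
\begin{enumerate}
\item $U$ is open in $U'$, hence smooth over $R$ of relative dimension $d_U=f+s-1$. The smooth proper models of the plane curves form a smooth family of genus $g$ over $U$, with an action of $\Gamma$.
\item The points of $U(\FF_q)$ define extensions of type $\tau$, and each element of $\sF_{q,\tau}$ comes from exactly $q^s/p$ points.
\item $U_\eta\cong\Conf_\eta\times\Af^s$, the curve being $w^p=\lambda^p\prod_{j\ge1}D_j^j$.
\end{enumerate}
\end{proposition}

\proof 1. Put $y_i=y^i/\prod_{j\ge2}D_j^{\lfloor ij/p\rfloor}$. The product $y_iy_{i'}$ is a multiple of $y_{i+i'}$. For $i\ge p$, the equation expresses $y_i$ as $b^\flat y_{i-p}$ plus multiples of the $y_{i-c}$ with $0<c<p$, because $c+\lfloor(i-c)j/p\rfloor\ge\lfloor ij/p\rfloor$. Hence $y_0,\dots,y_{p-1}$ is a basis of an $\cO[x]$-algebra $\mathcal A$, whose structure constants are polynomials in the $D_j$, $a^\flat$, $b^\flat$ depending only on $p$.

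In a geometric fibre, above a zero $\xi$ of $D_j$ where $b^\flat\neq0$, there is a single branch, on which $x-\xi$ and $y$ have valuations $p$ and $j$. The $y_i$ have there the valuations $0,\dots,p-1$ in some order, so $\mathcal A$ is normal above $\xi$. The same construction applies at infinity, with $pd-m$ in place of $j$. We obtain a proper flat curve over the open set where $b^\flat$ is prime to $D$, and $U$ is the locus where it is smooth. The action of $\Gamma$ extends by normality, and the genus is read from 2 or 3.

2. In characteristic $p$ the extension is given by $h=b/a^p$. At a zero $\xi$ of $D_j$ the jump is $p\,\ord_\xi a-j$. At another zero of $a$, smoothness means $b'(\xi)\ne0$, and the jump is $p\,\ord_\xi a-1$. At infinity it is $m-p\deg a$. Note that $a\neq0$, since $b'$ has zeros outside those of $D$. So the type is $\tau$.

Conversely, $K$ determines the $D_j$, and it determines $a$ up to a scalar. There is exactly one scalar for which a reduced equation gives a monic $b$, and this yields a point of $U$. The other points are obtained by adding $(u/a)^p-u/a$ to $h$. The bounds on the poles amount to $D\mid u$ and $\deg u<d$. There are $q^s$ such $u$, to be taken modulo $\FF_p\,a$.

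3. Take $D_1=F/(\lambda^pE)$. \qed

We now embed $U$ in a larger space of plane models. Let $P$ be the $R$-scheme of tuples $(D_2,\dots,D_{p-1},a,b)$, where $D_j$ is an effective divisor of degree $n_j$ on $\PP^1$, $\deg a<d$ and $\deg b\le m$. No divisibility is required. We view $a$ and $b$ as binary forms of degrees $d$ and $pd$, so that each $v\in P$ defines a curve $C_v$, finite of degree $p$ over $\PP^1$.

Let $P^\circ\subset P$ be the open set where the $D_j$ avoid $\infty$ and the coefficient $b_m$ of $x^m$ is invertible. Let $V\subset P^\circ$ be the affine space $b_m=1$. Let $Z\subset P^\circ_\eta$ be the locus where $E\mid F$ and $DF/E$ is squarefree. It is smooth of dimension
$$d_Z=f+d=d_U+N+1,$$
and normalisation gives a morphism $Z\to M_g$. The translations of $x$, the maps \eqref{Gauge} with $\deg u<d$ and the torus which scales $x$ and $y$ all act on $P$ over $R$ and preserve $Z\to M_g$. As $p\nmid m$, a subtorus acts on $b_m$ with weight $1$, which identifies $P^\circ$ with $\GG_m\times V$.

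\begin{lemma}\label{Immersion}
Let $\iota:U'\times\Af^N\to V$ be given by \eqref{Gauge} with $\deg u<N$. Over the open subset of $V$ where $D$ is squarefree, $\iota$ is finite and injective on geometric points. It induces an isomorphism $U_\eta\times\Af^N\to Z\cap V$.
\end{lemma}

\proof If $(\tilde a,\tilde b)$ is the image, then $\tilde a\equiv\lambda u$ and $\tilde b\equiv-u^p$ in the \'etale algebra $\cO[x]/(D)$. So the coefficients of $u$ are integral over the target, and over a field $u$ is unique. Then $u$ determines $a^\flat$ and $b^\flat$. In characteristic $0$ the congruence $\tilde a\equiv\lambda u$ can always be solved. Once $D\mid a$, the conditions $E\mid F$ and $E\mid b$ are equivalent. \qed

\section{Degeneracy of the plane models}

Let $\Sigma\subset P_k$ be the special fibre of the closure of $Z$. This section describes the points of $\Sigma$ which do not come from $U$.

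We will use the semicontinuity of the $\delta$-invariant. For a flat family of geometrically reduced curves over a trait, the $\delta$-invariant of a point of the special fibre is at least the sum of those of the geometric generic points which specialise to it. Indeed, after extending the trait, the normalisation of the family induces a partial normalisation of the special fibre whose local colength is this sum.

\begin{definition}[Level and label]
Let $v\in P(k)$ be such that $C_v$ is reduced, that is $a\ne0$ or $b'\ne0$. The \emph{level} $e_\xi$ of $\xi\in\PP^1(k)$ is the largest integer $e$ such that $p\,\ord_\xi a\ge e$ and $\ord_\xi(b-\Phi(u,a))\ge e$ for some $u$ regular at $\xi$.

In any characteristic, the \emph{label} of $\xi$ is $(\delta_\xi;\mu_2,\dots,\mu_{p-1})$, where $\delta_\xi$ is the $\delta$-invariant of $C_v$ above $\xi$ and $\mu_j=\ord_\xi D_j$. We put $|\mu_\xi|=\sum\mu_j$ and $\kappa_\xi=\sum(j-1)\mu_j$.
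\end{definition}

If $p\nmid e_\xi$, the local equation is $y^p-\beta x^{e_\xi}$, with $\beta\neq0$, plus terms of higher weight. If $p\mid e_\xi$, then $p\,\ord_\xi a=e_\xi$, for otherwise the term of degree $e_\xi$ of $b$ could be removed. In this case there are $p$ smooth branches with pairwise contact $e_\xi/p$. In both cases $\delta_\xi=\delta(e_\xi)$, where
$$\delta(e)=\tfrac12\bigl((p-1)(e-1)+\gcd(p,e)-1\bigr).$$
This is also the $\delta$-invariant of $w^p=x^e$ in characteristic $0$.

We call a label \emph{good} if it is zero, or if for some $j$ we have $|\mu_\xi|=\mu_j=1$ and $\delta_\xi=\delta(j)$. The other labels are \emph{bad}. Thus $Z$ is the set of points of $P^\circ_\eta$ whose labels at all $\xi\ne\infty$ are good. By lemma \ref{Immersion}, the points of $\Sigma\cap V$ with the same property form the open subset $\iota(U_k\times\Af^N)$ of $\Sigma\cap V$.

\begin{lemma}\label{Inequalities}
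Let $v\in\Sigma$ with $C_v$ reduced. At a zero $\xi\ne\infty$ of $D$ we have $p\,\ord_\xi a\ge\kappa_\xi+|\mu_\xi|$ and $e_\xi\ge\kappa_\xi+1$. If $a=0$, then $e_\infty\ge\kappa_\infty+pd-m$.
\end{lemma}

\proof The condition $E\mid F$ is closed and $F\equiv a^p$, which gives the first inequality. It implies the second one when $p\mid e_\xi$. When $p\nmid e_\xi$, the second one follows from semicontinuity, which gives $\delta_\xi\ge(p-1)\kappa_\xi/2$. If $a=0$, all levels are prime to $p$, and the same argument applies at infinity, where the generic curve has the further singularity $w^p=x^{pd-m}$. \qed

In particular, on $\Sigma\cap P^\circ$ a point $\xi\neq\infty$ with a bad label has level at least $2$.

\begin{proposition}\label{Dimension}
\begin{enumerate}
\item The set of $v\in\Sigma$ with $a=0$ and $b'\ne0$ has dimension at most $d_Z-s$.
\item For $L>0$, the set of $v\in\Sigma\cap P^\circ$ with $a\ne0$ which have a point $\xi\neq\infty$ of level at least $L$ has dimension at most $d_Z+1-L/p^2$.
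\end{enumerate}
\end{proposition}

\proof We use the relation $\sum_\xi\kappa_\xi=m+1-f$.

1. Fix the multiplicities of the $D_j$. At a zero $\xi\ne\infty$ of $D$, lemma \ref{Inequalities} says that $b'$ vanishes to order $\kappa_\xi$. These are $\kappa_\xi-\lfloor\kappa_\xi/p\rfloor\ge\kappa_\xi-|\mu_\xi|+1$ linear conditions on $b$, while the position of $\xi$ gives one parameter. At infinity we get at least $\kappa_\infty-\lceil\kappa_\infty/p\rceil\ge\kappa_\infty-|\mu_\infty|$ conditions. All these conditions bear on jets of $b$ of total length at most $\deg E\le m$, so they are independent. The dimension is therefore at most $m+1-\sum\kappa_\xi+N=f+N=d_Z-s$.

2. Consider the zeros of $D$ together with a point of level at least $L$. Fix the numbers $\mu_j$, $e_\xi$ and $o_\xi=\ord_\xi a$ at each of these points. Each $\xi$ gives one parameter and $o_\xi$ conditions on $a$. For given $a$, the class of $b$ modulo $(x-\xi)^{e_\xi}$ is that of some $\Phi(u,a)$, which depends only on $u$ modulo $(x-\xi)^{\lceil e_\xi/p\rceil}$. This gives $e_\xi-\lceil e_\xi/p\rceil$ conditions on $b$. The conditions are independent, because $\sum o_\xi\le\deg a$ and $\sum e_\xi\le p\deg a<m$.

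The pairs $(a,b)$ form a space of dimension $d_Z+\sum\kappa_\xi$. So our set has dimension at most $d_Z-\sum(c_\xi+c'_\xi)$, where
$$c_\xi=e_\xi-1-\kappa_\xi\ge0,\qquad c'_\xi=o_\xi-\lceil e_\xi/p\rceil\ge0 .$$
The inequality $\kappa_\xi+|\mu_\xi|\le p\,o_\xi$ gives $|\mu_\xi|\le pc'_\xi+c_\xi+p$. Hence
$$e_\xi\le1+c_\xi+(p-2)|\mu_\xi|\le p^2(c_\xi+c'_\xi+1),$$
and the result follows. \qed

We call \emph{stratum} the set of points of $P^\circ_k$ for which the nonzero labels of the points $\xi\neq\infty$ form a given multiset.

\begin{lemma}\label{Strata}
There are finitely many strata and they are locally closed. Let $Y$ be a stratum and choose one of its labels. Then the space $\tilde Y$ of pairs $(v,\xi)$, where $v\in Y$ and $\xi\neq\infty$ has this label, is a finite \'etale cover of $Y$ up to universal homeomorphisms.
\end{lemma}

\proof Put $\Delta(v)=\sum_{\xi\ne\infty}\delta_\xi[\xi]$. The set of pairs $(v,\Delta)$ with $\deg\Delta=r$ and $0\le\Delta\le\Delta(v)$ is constructible, and it is closed by semicontinuity. It is finite over $P^\circ_k$, because $\Delta(v)$ is supported on the zeros of $b'$, whose leading coefficient is invertible. So the locus $\deg\Delta(v)=r$ is locally closed, and $v\mapsto\Delta(v)$ becomes a morphism on it after a finite universal homeomorphism. It remains to stratify the tuples of divisors $(\Delta,D_2,\dots,D_{p-1})$ by their multiplicities. Each piece is universally homeomorphic to a space of coloured configurations of distinct points, for which the assertion is clear. \qed

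\section{Comparison with characteristic $0$}\label{SectionComparison}

This section is devoted to the following theorem.

\begin{theorem}\label{Comparison}
Let $\cL$ be a lisse $\QQ_\ell$-sheaf on $M_g$. The canonical Galois equivariant map
$$\HH^i_c(U_k,\cL)\longrightarrow\HH^i_c(U_{\bar\eta},\cL)$$
is an isomorphism for $i>2d_U+2-s/(6p^4)$.
\end{theorem}

We denote by $\cK$ the inverse image of $\cL$ on $Z$, extended by zero to $P_\eta$. We first study $\Psi\cK$ near a curve with a bad label at $x=0$, and then pass to the global statement.

\subsection{Nearby cycles at a bad point}

Fix a stratum $Y$, a bad label $(\delta;\mu_2,\dots,\mu_{p-1})$ of $Y$, and an integer $e\ge2$ with $\delta(e)=\delta$. Let $S\subset P_k$ be defined by
$$\ord_0D_j=\mu_j,\qquad p\,\ord_0a\ge e,\qquad\ord_0b\ge e,$$
together with $b_e\ne0$ if $p\nmid e$, and $a_{e/p}\ne0$ if $p\mid e$. On $S$ the point $0$ has level $e$ and the given label.

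If $p\mid e$ we put $S_0=S$. If $p\nmid e$ we put $r=p^2(e-1)$ and define $S_0\subset S$ by
$$a\equiv0,\qquad b\equiv b_ex^e\pmod{x^r}.$$
Let $i:S_0\to S$ be the inclusion, and let $\cM=(\Psi\cK)|_S\otimes1_{Y\cap S}$.

\begin{proposition}\label{Local}
The complex $i^!\cM$ vanishes at every point $v\in S_0$ where $a\ne0$.
\end{proposition}

The proof fills the rest of this subsection. For a $P$-scheme $X$ and a complex $\cN$ on $X_\eta$, put $\Theta(\cN)=i^!\bigl((\Psi\cN)|_S\otimes1_{Y\cap S}\bigr)$, where $S$, $S_0$ and $Y$ are replaced by their preimages in $X$. The functor $\Theta$ commutes with proper direct images and with smooth inverse images. We must show that $\Theta(\cK)$ vanishes at $v$.

We may assume that $v\in\Sigma$. Then the zeros of $D$ are among the zeros $\xi_0=0$, $\xi_1=\infty$, $\xi_2,\dots$ of the binary form $a$, and $C_v$ is smooth away from these. We work over the strict henselisation of $R$, on an \'etale neighbourhood $T$ of $v$ which we shrink freely.

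\step{Separation of the zeros of $a$}

The law
$$(a,b)*(\hat a,\hat b)=(a\hat a,\ a^p\hat b+\hat a^pb+\lambda^pb\hat b)$$
multiplies the polynomials $F$. In characteristic $p$ it adds the functions $b/a^p$. For each zero $\xi_l$, of order $o_l$, choose a coordinate vanishing at $\xi_l$. Consider the pairs $(a^{(l)},b^{(l)})$ of forms of degrees $o_l$ and $po_l$ such that, in this coordinate, $a^{(l)}$ is monic and $\deg b^{(l)}<po_l$. By the decomposition into partial fractions, the pair $(a,b)$ of $v$ is the product of such pairs and of a constant pair, and the product map is \'etale there.

So on $T$ the universal pair factors in this way, and each $D_j$ is a sum of divisors $D_j^{(l)}$ specialising to the $\xi_l$. The conditions $\deg a<d$, $\deg b\le m$ and $b_m\ne0$ bear only on the factor at infinity. Indeed $b=(a^{(1)})^p\hat b+b^{(1)}\hat F$, where $(\hat a,\hat b)$ is the product of the other factors and $\hat F=\hat a^p+\lambda^p\hat b$ is a unit at infinity.

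Near $\xi_l$, the product $(\hat a,\hat b)$ of the other factors defines an \'etale cover. If $\hat y$ is an \'etale local section of it, then $y=a^{(l)}\hat y+(\hat a+\lambda\hat y)y^{(l)}$ identifies our curve, over the $x$-line, with the plane model of $(a^{(l)},b^{(l)})$. We denote by $B'$ the parameter space of all the $(a^{(l)},b^{(l)},D_j^{(l)})$ with $l\ge1$.

\step{A weighted homogeneous model at $0$}

If $p\mid e$, let $B$ be the parameter space of $(a^{(0)},b^{(0)},D_j^{(0)})$. Then $T\to B\times B'$ is smooth.

If $p\nmid e$, we replace this factor by a truncation. Put $\varphi=\Phi(y,a)-b$ and let $Q\in(\varphi,\varphi_x)$ be the norm of $\varphi_x$ down to the $x$-line. On $S$ we have $\varphi_x=a^{p-2}a'y-b'$. With $\ord\,x=1$ we have $\ord\,y=e/p$ and $\ord\,a>e/p$, so the first term has order larger than $\ord\,b'=e-1$. Thus $Q$ vanishes at $0$ to order exactly $p(e-1)$ on all of $S$. Let $Q_0$ be the corresponding monic factor of $Q$ over $T$.

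We now redefine $(a^{(0)},b^{(0)})$ as the remainder of $(a,b)$ modulo $Q_0^p$, which has degree $r$. We let $B$ be the space of $(a^{(0)},b^{(0)},D_j^{(0)})$, where the two polynomials have degree $<r$ and $b^{(0)}_e$ is invertible. By lemma \ref{Tougeron}, the plane models of $(a,b)$ and of $(a^{(0)},b^{(0)})$ are \'etale locally isomorphic, by an isomorphism which fixes the singular points. As $Q_0^p$ is a $p$-th power, the differential at $v$ of the remainder is the truncation modulo $x^r$. Since $o_0\ge r$, the map $T\to B\times B'$ is again smooth. On $S$ we have $Q_0^p=x^r$.

In both cases, give $x$ and $y$ the weights $w_x=p/\gcd(p,e)$ and $w_y=e/\gcd(p,e)$. Give the coordinates of $B$ the weights which make $\varphi_0=\Phi(y,a^{(0)})-b^{(0)}$ and the monic polynomials $D_j^{(0)}$ homogeneous. Then $B=B_{\rm low}\times B_{\rm mid}\times B_{\rm high}$, the weights being respectively positive, zero and negative. The last two factors are trivial if $p\mid e$.

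In $T_k$, the subset $S$ is the preimage of the origin of $B_{\rm low}$. Indeed it is contained in this preimage, and both are smooth of the same dimension. Inside $S$, the subset $S_0$ is the preimage of the origin of $B_{\rm high}$. In $T_\eta$, the preimage of the origin of $B_{\rm low}$ does not meet $Z$, because the point $0$ has there our bad label.

\step{Blowing up}

Write $w_\alpha$ for the absolute value of the weight of the coordinate of index $\alpha$. Extract a $w_\alpha$-th root of each coordinate of $B_{\rm low}$, and then blow up the origin. This gives a proper $B$-scheme. On the generic fibre, the direct image of its constant sheaf contains the constant sheaf as a direct summand, and this persists after base change. So it is enough to prove the vanishing at each point $v'$ above $v$.

This scheme is covered by charts $W=\Af^1\times H\times B_{\rm mid}\times B_{\rm high}$, where $H$ is the space of tuples $(z_\alpha)$ with one given entry equal to $1$. If $t$ is the coordinate of $\Af^1$, the coordinates of $B_{\rm low}$ are the $(tz_\alpha)^{w_\alpha}$. Denote by $c_\alpha$ the coordinates of $B_{\rm high}$, and define
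$$\gamma:W\times B'\longrightarrow I:=H\times B_{\rm mid}\times B_{\rm high}\times B'$$
by forgetting $t$ and replacing $c_\alpha$ by $t^{w_\alpha}c_\alpha$.

We modify the curve over $T_W=T\times_BW$ by the blowing-up of $(x,y,t)$ with weights $(w_x,w_y,1)$. Explicitly, put $x=t_1^{w_x}\tilde x$, $y=t_1^{w_y}\tilde y$ and $t=t_1t_2$. Then $t_1^{-pw_y}\varphi_0$ is the polynomial $\varphi_0(\tilde x,\tilde y)$ with low coefficients $(t_2z_\alpha)^{w_\alpha}$ and high coefficients $t_1^{w_\alpha}c_\alpha$. The new curve $C'$ is the quotient by $\GG_m$ of the part of its zero locus where $(\tilde x,\tilde y,t_2)\ne0$. There are three kinds of points.
\begin{itemize}
\item Where $t_1\ne0$, nothing has changed.
\item Where $t_2\ne0$, we may set $t_2=1$. The curve and the divisors $D_j^{(0)}$ are then inverse images by $\gamma$.
\item Where $t_1=t_2=0$, the equation in the special fibre is $\tilde y^p=b_e\tilde x^e$ or $\Phi(\tilde y,\tilde x^{e/p})=0$. Away from the origin this is smooth and $\GG_m$ acts freely. So $C'$ has there nodes of thickness $t$.
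\end{itemize}

Hence each singular point of $C'_{v'}$ is a node of thickness $t$, or has an \'etale neighbourhood which comes from a curve over $I$. Now $Z$ and $Y$ are defined by the labels and by conditions on the factor at infinity. So, after replacing $I$ and $T_W$ by \'etale neighbourhoods, there are constructible subsets $Z_I\subset I_\eta$ and $Y_I\subset I_k$ such that, on $T_W$,
\begin{equation}\label{Pullback}
Z=\{t\ne0\}\cap\gamma^{-1}(Z_I),\qquad Y\cap S=\{t=0\}\cap\gamma^{-1}(Y_I).
\end{equation}

\step{Reduction to a nodal curve}

Cut $Z_I$ into irreducible locally closed pieces. Then $\cK$ is an iterated extension of the corresponding extensions by zero, and we may treat one piece at a time. By noetherian induction we may also replace the piece by a dense open subset. We still call it $Z_I$.

Apply lemma \ref{Nodal} to the finitely many curves over $I$ found above, restricted to the closure of $Z_I$. We get an alteration $\tilde I$ of this closure, over which they have nodal modifications which are isomorphisms over their smooth loci. After shrinking $Z_I$, the alteration is finite \'etale over $Z_I$ and the modifications are smooth there.

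On $\tilde T=T_W\times_I\tilde I$, these modifications glue with the rest of $C'$ into a proper nodal curve $\tilde C$, which is an algebraic space. Over the preimage of $Z$ it is the smooth curve which defines $Z\to M_g$. Each of its nodes has as thickness either $t$ or a function on an \'etale neighbourhood in $\tilde I$. Since $\cK$ is a direct summand of the direct image of its inverse image on $\tilde T$, it is enough to prove the vanishing at each point $\tilde v$ of $\tilde T$ above $v'$.

\step{Hyperbolic localisation}

We may assume that $\tilde v$ is in the closure of the preimage of $Z$, so that $\tilde C$ is connected of genus $g$ near $\tilde v$. By Nakayama's lemma we may also replace $\cL$ by the reduction modulo $\ell$ of a lattice. Replace $\tilde I$ by an affine \'etale neighbourhood on which the thicknesses $h_1,h_2,\dots$ other than $t$ are defined, and put $\tilde W=(W\times B')\times_I\tilde I$. The morphism $\tilde T\to\tilde W$ is smooth.

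By lemma \ref{Kummer} and \eqref{Pullback}, the sheaf $\cK$ is, near $\tilde v$, the inverse image of a sheaf $\cN$ on $\tilde W_\eta$ of the following form. It is the extension by zero from $\{t\ne0\}\cap\gamma^{-1}(Z_I)$ of $(t,\dots,t,h_1,h_2,\dots)^*\cG$, where $\cG$ is a local system on a torus, trivialised by the $\nu$-th power map.

Let $\varrho\in\GG_m$ act on $\tilde W$ by
$$t\mapsto\varrho^{-\nu}t,\qquad c_\alpha\mapsto\varrho^{\nu w_\alpha}c_\alpha,$$
and trivially on $\tilde I$. This makes sense because $\gamma$ is invariant, and $\cN$ is equivariant. The attractor is $\{t=0\}$, whose special fibre is the preimage of $S$. The fixed locus is $\{t=0,\ c_\alpha=0\}$, whose special fibre is the preimage of $S_0$. Let $\pi$ be the projection from the first to the second.

As $\cN$ vanishes on $\{t=0\}$, the first part of theorem \ref{Hyperbolic} gives $\pi_!((\Psi\cN)|_{t=0})=0$. On $\{t=0\}$ the map $\gamma$ factors through $\pi$. So by \eqref{Pullback} and the projection formula, the vanishing persists after tensoring with $1_{Y\cap S}$. By the second part of theorem \ref{Hyperbolic}, this means that $\Theta(\cN)=0$. \qed

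\subsection{Proof of Theorem \ref{Comparison}}

Put $L=s/(6p^2)$ and $\sigma=s/(6p^4)$.

\step{Reduction to the bad strata}

The action of $\GG_m$ with weights $p$ on $x$ and $m$ on $y$ contracts $V$ to a point. Theorem \ref{Hyperbolic} and lemma \ref{Immersion} therefore give
$$\HH^*_c(V_k,\Psi\cK)\cong\HH^*_c(V_{\bar\eta},\cK)=\HH^*_c(U_{\bar\eta}\times\Af^N,\cL).$$
Since $U$ is smooth over $R$ and $\cL$ is lisse on it, the same lemma shows that $\Psi\cK=\cL$ on the open subset $\iota(U_k\times\Af^N)$ of $\Sigma\cap V$. Up to a shift by $2N$ and a twist, the cone of the map of the theorem is thus the cohomology with compact support of $\Psi\cK$ on the complement. Recall that $P^\circ=\GG_m\times V$ and $d_Z=d_U+N+1$. It is therefore enough to prove, for each stratum $Y$ with a bad label, that
\begin{equation}\label{Goal}
\HH^n_c(Y,\Psi\cK)=0\qquad\textrm{for }n>2d_Z+1-\sigma .
\end{equation}

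Choose a bad label of $Y$. By lemma \ref{Strata} and the trace map, we may replace $Y$ by $\tilde Y$. We may then restrict to the locally closed part $\tilde Y_e$ where the marked point has a given level $e\ge2$. By lemma \ref{Perverse}, $\Psi\cK$ lies in $\pD^{\le d_Z}$.

\step{The case $e\ge L$}

By proposition \ref{Dimension}, the support of $\Psi\cK$ on $\tilde Y_e$ has dimension at most $d_Z+1-\sigma$. So \eqref{Goal} holds for $\tilde Y_e$ by lemma \ref{Perverse}.

\step{The case $e<L$}

We use the notation of the previous subsection. Applying \eqref{Gauge} with $\deg u<e/p$, and then a translation of $x$, we get a surjective morphism
$$\Af^1\times\Af^{\lceil e/p\rceil}\times(Y\cap S)\longrightarrow\tilde Y_e .$$
It is injective, because $\ord_0\Phi(u,a)=p\,\ord_0u<e$ for such a $u\neq0$. It is finite, because the $p$-th power of each coefficient of $u$ is an affine linear function of these coefficients over the target. So it is a universal homeomorphism. As $\Psi\cK$ is equivariant, we get, up to a twist,
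$$\HH^n_c(\tilde Y_e,\Psi\cK)=\HH_c^{n-2-2\lceil e/p\rceil}(S,\cM).$$

The action
$$(D_j,a,b)\longmapsto\bigl(D_j(\varrho^px),\ \varrho^{-e}a(\varrho^px),\ \varrho^{-pe}b(\varrho^px)\bigr)$$
contracts the affine schemes $S$ and $S_0$ onto the same fixed locus, and $\cM$ is equivariant. Applying the second part of theorem \ref{Hyperbolic} to both, we find
$$\HH^*_c(S,\cM)=\HH^*_c(S_0,i^!\cM).$$
The subscheme $S_0$ is defined by at most $2p^2e$ equations, so $i^!\cM\in\pD^{\le d_Z+2p^2e}$. By proposition \ref{Local}, this complex is supported on the points of $\Sigma\cap S$ where $a=0$. At such a point $p\nmid e$, hence $b'\neq0$. So the support has dimension at most $d_Z-s$ by proposition \ref{Dimension}. It follows that $\HH^n_c(\tilde Y_e,\Psi\cK)$ vanishes as soon as
$$n>2d_Z-s+2p^2e+2+2\lceil e/p\rceil .$$
The right hand side is at most $2d_Z-s+3p^2e\le2d_Z-s/2$, which proves \eqref{Goal}. \qed

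\section{Distribution of the class groups}

We now turn to the arithmetic consequences. Let $A$ be a finite $\ZZ[\zeta]$-module of exponent $n$ prime to $p$. Let $J$ be the Jacobian of the universal curve over $U$, and let $\sH\to U$ be the finite \'etale scheme of $\Gamma$-equivariant surjections $J[n]\to A$.

For an extension $K$ there is a single point at infinity, and it is rational, so $\Cl(K)=J(\FF_q)$. By Lang's theorem, $\Cl(K)/n$ is the module of coinvariants of Frobenius in $J[n]$. Proposition \ref{Lifting} then gives
\begin{equation}\label{Ratio}
\frac1{|\sF_{q,\tau}|}\sum_{K\in\sF_{q,\tau}}|\Sur_\Gamma(\Cl(K),A)|=\frac{|\sH(\FF_q)|}{|U(\FF_q)|}.
\end{equation}

Theorem \ref{Comparison} says nothing in low degrees, so we need a bound for the Betti numbers which is proved directly in characteristic $p$.

\begin{lemma}\label{Betti}
There is a constant $C$, depending only on $p$ and $A$, such that $\sum_i\dim\HH^i_c(\sH_k)\le C^f$.
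\end{lemma}

\proof By a theorem of Wan and Zhang (\cite{WZ}, \S1.1), a closed subset of $\Af^r$ defined by any number of equations of degree at most $c$ has total compactly supported Betti number at most $3(24c+12)^r$. So we look for presentations with $O(f)$ variables and equations of bounded degree.

The polynomial $\beta=b'D/E$ has degree $f-2$ and leading coefficient $m\neq0$. The conditions which define $U_k$, including that $D$ is squarefree, say exactly that $a$ and $\beta$ are coprime. Adding as variables the coefficients of the unique reduced B\'ezout relation presents $U_k$ in the required way.

The scheme $\sH_k$ is open and closed in a fibre power of $J[n]$ whose exponent depends only on $A$. By Riemann--Roch, the ideals of colength $2g$ of the algebra $\mathcal A$ of proposition \ref{Lifting} form an $\Af^g$-bundle over $J$. So we may replace $J[n]$ by the scheme of ideals $\mathfrak a$ of colength $2g$ such that $\mathfrak a^n$ is principal.

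Such an ideal has a unique $k[x]$-basis in Hermite normal form with respect to $y_0,\dots,y_{p-1}$. The degrees of the diagonal entries cut our scheme into at most $(2g+1)^p$ locally closed pieces. On each piece the conditions on the basis are the following.
\begin{itemize}
\item The product of each basis element by each $y_i$ is a $k[x]$-linear combination of the basis.
\item Some element of $\mathcal A$ with a pole of order $2gn$ at infinity and leading coefficient $1$ divides all the products of $n$ basis elements.
\end{itemize}
The coefficients, the generator and the quotients which occur are unique, vary algebraically, and consist of boundedly many polynomials of degree $O(f)$. We take their coefficients as further variables. The equations then have degree bounded in terms of $p$ and $n$. The same holds for fibre powers, and we add up the bounds for the pieces. \qed

The Weil pairing defines a $\Gamma$-invariant section of $(\wedge^2J[n])(-1)$. Taking its image gives a morphism from $\sH$ to the finite \'etale $R$-scheme $(\wedge^2A)^\Gamma(-1)$. We denote its fibres by $\sH^\omega$.

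\begin{lemma}\label{Components}
Let $\epsilon>0$. There is $\theta_0>0$ such that, for every $\epsilon$-balanced type with $f$ large and every $\omega$, the map $\HH^i_c(U_k)\to\HH^i_c(\sH^\omega_k)$ is an isomorphism for $i\ge2d_U-\theta_0f$.
\end{lemma}

\proof The cover $\sH^\omega$ is open and closed in the inverse image of the finite \'etale cover $\mathrm{Hom}(J[n],A)$ of $M_g$. By theorem \ref{Comparison} and the inequality $s\ge\epsilon f$, it is enough to prove the assertion over $\CC$.

Put $G=A\rtimes\Gamma$. As $\lambda$ is invertible on $A$, the elements of $G$ above $j\in\Gamma\setminus\{0\}$ form one conjugacy class $c_j$, and they have order $p$. Hence $\sH_\CC$ is the product of $\Af^s$ and of the Hurwitz space of connected pointed $G$-covers of the affine line which have $n_j$ branch points of class $c_j$ and monodromy $(0,m)$ at infinity.

Landesman and Levy prove (\cite{LL2}, Theorem 1.4.2) that there are constants $I_0,J_0$, depending only on $G$, with the following property. If all the $n_j$ exceed $I_0i+J_0$, then each component of this Hurwitz space has the same rational homology in degree $i$ as $\Conf$, through the projection. All the $n_j$ are at least $\epsilon f$. So by Poincar\'e duality, it remains to see that each $\sH^\omega_\CC$ is connected and nonempty.

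When all the $n_j$ are large, the components with given monodromy at infinity form a torsor under a quotient of $\HH_2(G,\ZZ)$ (\cite{Wood}, Theorems 2.5 and 3.1). Here $\HH_2(G,\ZZ)=(\wedge^2A)_\Gamma\cong(\wedge^2A)^\Gamma$. So it is enough to show that every $\omega$ occurs.

The module $J[n]$ is free of rank $f-2$ over $\ZZ[\zeta]/n$. This ring is \'etale and quadratic over the ring of invariants of $\zeta\mapsto\zeta^{-1}$, and the Weil pairing comes from a unimodular hermitian form. So $J[n]$ has $\lfloor f/2\rfloor-1$ hyperbolic planes as an orthogonal summand. Send the standard basis of the $i$-th plane to a pair $(\alpha_i,\alpha'_i)$ of elements of $A$, and send the complement to $0$. With a suitable normalisation we get
$$\omega=\sum_i\sum_{\gamma\in\Gamma}\gamma\alpha_i\wedge\gamma\alpha'_i .$$
For $f$ large, every invariant element has this form. Further pairs $(\alpha_i,0)$ make the map surjective without changing $\omega$. \qed

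\begin{theorem}\label{Moments}
Let $A$ be a finite $\ZZ[\zeta]$-module of order prime to $p$, and let $\epsilon>0$. There are constants $q_0$, $f_0$ and $\theta>0$ with the following property. For every power $q\ge q_0$ of $p$ and every $\epsilon$-balanced type $\tau$ with $f\ge f_0$, we have $|\sF_{q,\tau}|\ge\frac p2\,q^{f-1}$ and
$$\left|\ \frac1{|\sF_{q,\tau}|}\sum_{K\in\sF_{q,\tau}}|\Sur_\Gamma(\Cl(K),A)|-\bigl|(\wedge^2A)^\Gamma[q-1]\bigr|\ \right|\le q^{-\theta f}.$$
\end{theorem}

\proof The eigenvalues of Frobenius on $\HH^i_c$ have absolute value at most $q^{i/2}$ (cf. \cite{Deligne}). Only the $\omega$ fixed by Frobenius contribute to $\sH(\FF_q)$, and these are the elements killed by $q-1$. So the trace formula and lemmas \ref{Betti} and \ref{Components} give
$$|\sH(\FF_q)|=\bigl|(\wedge^2A)^\Gamma[q-1]\bigr|\cdot|U(\FF_q)|+O\bigl(C^fq^{d_U-\theta_0f/2}\bigr).$$

The space $\Conf$ is a quotient of the complement of the braid arrangement by a free action of a finite group. So its cohomology is the same Galois module in both characteristics. Its total dimension is at most $(2p)^f$, which bounds the number of its Fox--Neuwirth cells. Theorem \ref{Comparison} for the constant sheaf therefore gives, after enlarging $C$,
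$$|U(\FF_q)|=q^s|\Conf(\FF_q)|+O\bigl(C^fq^{d_U-\theta_0f/2}\bigr).$$
The square of a prime $\mathfrak p$ of $\FF_q[x]$ divides $D_1\cdots D_{p-1}$ for a proportion at most $p^2q^{-2\deg\mathfrak p}$ of the tuples of monic polynomials. Hence $|\Conf(\FF_q)|\ge q^{f-1}(1-p^2/(q-1))$.

Choose $q_0$ large, and in particular such that $C\le q_0^{\theta_0/4}$. For $f$ large we get $|U(\FF_q)|\ge\frac12q^{d_U}$. Both assertions now follow from proposition \ref{Lifting} and \eqref{Ratio}, with $\theta=\theta_0/8$. \qed

We can now prove the result announced in the introduction.

\begin{theorem}\label{Distribution}
Let $p$ be an odd prime, $\ell\ne p$ a prime and $A$ a finite $\ZZ[\zeta]$-module of $\ell$-power order. Then \eqref{Main} holds, where $q$ runs over the powers of $p$ which are not congruent to $1$ modulo $\ell$.
\end{theorem}

\proof By \eqref{Formulas}, the admissible types with given $f$ are the integer points of the simplex
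$$n_j\ge0,\qquad\sum_{j\ge2}(p+1-j)n_j<f-1$$
which satisfy $\sum_{j\ge2}(j-1)n_j\not\equiv1-f\bmod p$. For $f$ large, the proportion of those which are not $\epsilon$-balanced is $O(\epsilon)$, with a constant depending only on $p$.

Each type contains at most $pq^{f-1}$ extensions, by proposition \ref{Lifting}. Each balanced type contains at least half as many when $q$ and $f$ are large, by theorem \ref{Moments}. So the extensions whose type is not $\epsilon$-balanced then form a proportion $O(\epsilon)$ of $\sF_{q,f}$.

Suppose that the theorem is false. Then there are sequences $q_i,f_i\to\infty$ along which the difference in \eqref{Main} is bounded away from $0$. For $\epsilon$ small enough, this remains true if we keep only the extensions of $\epsilon$-balanced type. Let $X_i$ be the module $\Cl(K)\otimes\ZZ_\ell$, for $K$ chosen uniformly among these.

Since $\ell\nmid q_i-1$, theorem \ref{Moments} shows that the expectation of $|\Sur_\Gamma(X_i,A')|$ tends to $1$ for every finite $\ZZ[\zeta]\otimes\ZZ_\ell$-module $A'$. By a theorem of Wang and Wood (\cite{WW}, \S6), this convergence of all the moments implies that the probability of $X_i\cong A$ tends to $\mu(A)$. This is a contradiction. \qed

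\appendix
\section{Some results on sheaves and on relative curves}

We call a complex \emph{equivariant} under a group action if its inverse images by the action and by the projection are isomorphic. For an action of $\GG_m$ on an affine scheme $X$, the attractor $X^+$ is the closed subscheme of the points which have a limit at $0$. We denote by $\pi:X^+\to X^0$ the limit map to the fixed locus and by $i:X^0\to X^+$ the inclusion.

\begin{theorem}[Braden, Richarz]\label{Hyperbolic}
Let $X$ be affine of finite type over $R$, or over its strict henselisation, with an action of $\GG_m$.
\begin{enumerate}
\item For $\cN$ equivariant on $X_\eta$, the canonical map $\pi_!((\Psi\cN)|_{X^+})\to\Psi(\pi_!(\cN|_{X^+}))$ is an isomorphism.
\item For $\cM$ equivariant on $X^+_k$, we have $i^!\cM\cong\pi_!\cM$.
\end{enumerate}
\end{theorem}

\proof See \cite{Richarz}, Theorems 3.3 and 2.6, the latter being applied to $X^+_k$. The statements are given there for torsion coefficients. They pass to the limit for complexes with an equivariant integral model, which is the case for all those we use. \qed

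We denote by $\pD^{\le n}$ the category of complexes on a variety whose $j$-th cohomology sheaf has support of dimension at most $n-j$ for every $j$.

\begin{lemma}\label{Perverse}
The category $\pD^{\le n}$ is preserved by $\Psi$, by quasi-finite inverse images and by extension by zero. If $i$ is a closed immersion defined by $c$ equations, then $i^!$ sends $\pD^{\le n}$ to $\pD^{\le n+c}$. If $\cM\in\pD^{\le n}$ has support of dimension at most $n'$, then $\HH^j_c(\cM)=0$ for $j>n+n'$.
\end{lemma}

\proof For $\Psi$, see \cite{BBD}, 4.4.2. The assertion on $i^!$ follows from Artin's theorem (\cite{BBD}, 4.1.1), since the complement is covered by $c$ open subsets whose inclusions are affine. The rest follows from the definition and from the hypercohomology spectral sequence. \qed

The next lemma is a form of the implicit function theorem of Tougeron \cite{Tougeron}.

\begin{lemma}\label{Tougeron}
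Let $T$ be a strictly henselian local scheme and $(\cO,\mathfrak m)$ the henselisation of $\Af^2_T$ at the origin of the closed fibre. Let $\varphi,\varphi_0$ be polynomials such that $\varphi$ and $\mathfrak j=(\varphi_x,\varphi_y)$ lie in $\mathfrak m$. Suppose that $\varphi_0-\varphi\in Q^3\cO$ for some $Q\in(\varphi)+\mathfrak j$. Then a $T$-automorphism of $\cO$, congruent to the identity modulo $\mathfrak j$, sends $\varphi$ to $\varphi_0$ up to a unit.
\end{lemma}

\proof Write $z=(x,y)$ and let $\varphi_1,\varphi_2$ be the partial derivatives. As $Q^3\in\mathfrak m\varphi+\mathfrak m\mathfrak j^2$, the element $\varphi_0$ is, up to a unit, $\varphi+\sum c_{ij}\varphi_i\varphi_j$ with $c_{ij}\in\mathfrak m$. Substitute $z_i+\sum_j\alpha_{ij}\varphi_j$ for $z_i$. By Taylor's formula, $\varphi$ becomes $\varphi+\sum(\alpha_{ij}+r_{ij})\varphi_i\varphi_j$, where $r_{ij}$ is a polynomial in the $\alpha$'s without terms of degree less than $2$. Hensel's lemma solves $\alpha_{ij}+r_{ij}=c_{ij}$ in $\mathfrak m$. The substitution is the identity modulo $\mathfrak m^2$, hence an automorphism. \qed

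\begin{lemma}\label{Nodal}
Let $I$ be an integral scheme of finite type over $R$, or over its strict henselisation, with generic point of characteristic $0$. Let $X\to I$ be a flat curve, not necessarily proper, with reduced generic fibre. Then there are an alteration $\tilde I\to I$ and a proper morphism $\tilde X\to X\times_I\tilde I$, which is an isomorphism over the smooth locus, such that $\tilde X\to\tilde I$ is nodal with smooth generic fibre.
\end{lemma}

\proof Blow up an ideal, supported on the nonsmooth locus, which normalises the generic fibre. Make the result flat by a modification of $I$ (\cite{RG}, 5.2.2). Then take the stable modification after a normal alteration of the base. It exists and is an isomorphism over the nodal locus by \cite{Temkin}, Theorem 1.5 and Corollary 1.3. \qed

\begin{lemma}\label{Kummer}
Let $\cL$ be a local system of $\FF_\ell$-vector spaces on $M_g$. Let $C\to T$ be a proper nodal curve with connected fibres of genus $g$ over an $R$-scheme, and let $v\in T(k)$. Let $h_1,\dots,h_r$ be thicknesses of the nodes of $C_v$. Then there is a local system $\cG$ on $\GG_m^r$, trivialised by the $\nu$-th power map for some $\nu$ prime to $p$, such that $\cL\cong(h_1,\dots,h_r)^*\cG$ on the locus $h_1\cdots h_r\ne0$ of an \'etale neighbourhood of $v$.
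\end{lemma}

\proof The base of the strictly henselian versal deformation of $C_v$ is regular. The singular curves form in it a normal crossings divisor, defined by the thicknesses. The generic points of this divisor have characteristic $0$, so $\cL$ is tame along it. By Abhyankar's lemma (\cite{SGA1}, XIII, 5.3), it is trivialised by $\nu$-th roots of the thicknesses, with $p\nmid\nu$. The inverse images of these thicknesses on $T$ differ from the $h_i$ by units, and units have $\nu$-th roots \'etale locally. \qed

\end{document}
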